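\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,esint}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\rn{\mathbb R^n}
\def\A{\mathbb A}
\def\d{\mathrm d}
\def\eps{\varepsilon}
\def\cs{\mathsf{cs}}
\def\loc{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Poincar\'e-Sobolev inequalities for connections]{Poincar\'e-Sobolev inequalities for connections with rearrangement-invariant norms on the entire space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46E35, 46E30, 53C07, 58E15}
\keywords{Poincar\'e-Sobolev inequality, rearrangement-invariant spaces, optimal spaces, curvature, gauge fixing}

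\begin{abstract}
Inequalities of the type $\|A^g\|_{Y(\rn)}\le C\|F_A\|_{X(\rn)}$ are proved. Here $A$ is a smooth connection with a compact structure group $G$, $F_A$ is its curvature, $g$ is a gauge depending on $A$, and $X$, $Y$ are rearrangement-invariant spaces. No smallness is assumed, and $C$ is independent of $A$. Under a condition on the Boyd indices of $X$, the optimal space $Y$ is the same as in the scalar Poincar\'e-Sobolev inequality. In particular, the inequality holds with $X=L^p$ and $Y=L^{\frac{np}{n-p},p}$ for every $p\in(1,n)$ other than $\frac n2$. This includes the Yang--Mills energy in all dimensions $n\ge5$. For $p=\frac n2$ the inequality fails whenever $\pi_{n-1}(G)\ne0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, $p\in[1,n)$ and $p^*=\frac{np}{n-p}$. The Poincar\'e-Sobolev inequality on the entire space says that every weakly differentiable function $u$ with $\nabla u\in L^p$ admits a constant $\lambda$ such that
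\begin{equation}\label{scalar}
\|u-\lambda\|_{L^{p^*}(\rn)}\le C\|\nabla u\|_{L^p(\rn)}.
\end{equation}
Rabier \cite{Ra} proved the limiting version, with $L^{n,1}$ on the right and $L^\infty$ on the left. Mihula \cite{Mi} obtained both from a single theorem, in which $L^p$ is replaced by a rearrangement-invariant space $X$ and $L^{p^*}$ by the optimal space $X^1$. The latter is the smallest rearrangement-invariant space $Y$ for which
\begin{equation}\label{hardy}
\|H\phi\|_{Y}\le C\|\phi\|_{X}\quad\text{for all }\phi\ge0,
\qquad H\phi(t)=\int_t^\infty\phi(u)u^{\frac1n-1}\,\d u.
\end{equation}

These results bound the distance to the kernel of an operator by the size of its value. We ask whether the same principle, with the same optimal spaces, holds for the basic nonlinear first-order operator of geometry, the curvature $F_A=\d A+A\wedge A$ of a connection $A$. The constants are then replaced by the pure gauge connections $-\d g\,g^{-1}$, where $g$ takes values in a compact Lie group $G$. With $A^g=g^{-1}\d g+g^{-1}Ag$, the counterpart of \eqref{scalar} reads
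\begin{equation}\label{gauge}
\|A^g\|_{L^{p^*}(\rn)}\le C\|F_A\|_{L^p(\rn)}\quad\text{for a suitable }g.
\end{equation}

For abelian $G$ and $p>1$ this is linear potential theory. For other groups, gauges cannot be averaged, and there are topological obstructions to gluing them. The radial gauge gives an $L^p$ bound on balls, with no gain of integrability. Uhlenbeck's theorem \cite{Uh} gives the gain if $\|F_A\|_{L^{n/2}}$ is small. Meyer and Rivi\`ere \cite{MR} and Tao and Tian \cite{TT} replaced this hypothesis by the smallness of a scale-invariant Morrey norm. Without smallness, Petrache and Rivi\`ere \cite{PR} treated $n=4$, $p=2$, $G=SU(2)$. They observed that no $L^4$ bound is possible, and they bounded $\|A^g\|_{L^{4,\infty}}$ by a nonlinear function of the energy. Wang \cite{Wa} obtained a related bound in a Coulomb gauge. A quantitative gauge fixing in dimension two appears in \cite[Section~13.6]{BCHZ}. As far as we know, the literature contains no instance of \eqref{gauge} for a nonabelian group and arbitrarily large curvature.

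Our main results are in Section~\ref{sec:ri}. We show that, under a condition on the Boyd indices of $X$, the inequality \eqref{hardy} implies
\[
\|A^g\|_{Y}\le C\|F_A\|_{X}
\]
for every smooth connection and a suitable gauge. The converse holds when the upper index of $X$ is less than $n$. Thus the optimal space in the nonlinear problem is again $X^1$. The proof gives two potential estimates of independent interest. One of them states that, for $s>\frac n2$, every connection has a gauge in which it is bounded \emph{pointwise} by a Wolff potential of $|F_A|^s$.

In Section~\ref{sec:leb} we deduce that \eqref{gauge} holds for every $p\in(1,n)$ with $p\ne\frac n2$, and we show that the exception is genuine. The range $p<\frac n2$ is the supercritical one. There the curvature may concentrate at arbitrarily small scales, and singular gauges cannot be avoided. Section~\ref{sec:ex} contains examples.

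Several ideas are borrowed. Rounding real cochains to integral ones in order to control homotopies is due to Chambers, Dotterrer, Manin and Weinberger \cite{CDMW}; see also \cite{Ma}. We apply it to Chern--Simons forms, on a triangulation whose mesh is dictated by the curvature. Generic skeleta and homogeneous extensions come from the theory of Sobolev maps \cite{Wh,Be}. Fixing a gauge scale by scale on a lattice goes back to Ba\l aban \cite{Ba}; see also \cite{Ch}. The passage from balls to the entire space follows \cite{Mi}.

\section{Preliminaries}

We write $P\lesssim Q$ if $P\le CQ$, where $C$ may depend on $n$, $G$ and the exponents and spaces involved, but not on the connection.

We use the theory of rearrangement-invariant spaces as presented in \cite{BS}, and we denote a space over $\rn$ and its representation space over $(0,\infty)$ by the same letter. As usual, $\phi^*$ is the nonincreasing rearrangement and $\phi^{**}(t)=\frac1t\int_0^t\phi^*$. The \emph{Boyd indices} $p_X\le q_X$ are normalized so that both equal $p$ for $X=L^p$. Let $M$ be the centered maximal operator and $I_1\phi=|x|^{1-n}*\phi$. By the estimate $(M\phi)^*\lesssim\phi^{**}$ and Boyd's theorem \cite[Chapter~3]{BS}, for $\phi\ge0$,
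\begin{align}
\big\|\big((M\phi^s)^{1/s}\big)^{**}\big\|_X&\lesssim\|\phi\|_X&&\text{if }1\le s<p_X,\label{boyd1}\\
\Big\|t^{-\alpha}\int_t^\infty\phi(u)u^{\alpha-1}\,\d u\Big\|_X&\lesssim\|\phi\|_X&&\text{if }0<\alpha<1/q_X.\label{boyd2}
\end{align}
We also use O'Neil's inequality $(I_1\phi)^*\lesssim H(\phi^{**})$ \cite{ON}.

Throughout, $G$ is a compact connected Lie group, realized as a group of unitary matrices with the Hilbert--Schmidt norm. A \emph{connection} is a smooth $1$-form $A$ on $\rn$ with values in the Lie algebra $\mathfrak g$. We set
\[
f=|F_A|,\qquad m_s(x,t)=\Big(\fint_{B(x,t)}f^s\Big)^{1/s},\qquad W_s(x)=\int_0^\infty m_s(x,t)\,\d t.
\]
Thus $W_s$ is a Wolff potential of $f^s$, it increases with $s$, and $W_1$ is a multiple of $I_1f$. If $W_s$ is finite at one point, it is locally bounded.

A \emph{gauge} is a $G$-valued Sobolev map. For matrix-valued $S$ we write $DS=\d S+AS$. For gauges $g,\sigma,h$ we have $|A^g|=|Dg|$ and
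\begin{equation}\label{prod}
|\d(\sigma^{-1}g)|\le|D\sigma|+|Dg|,\qquad |D(\sigma h)|\le|D\sigma|+|\d h|.
\end{equation}
Let $\Pi$ be the nearest point projection onto $G$, defined on a small tubular neighborhood of $G$. It commutes with multiplication by elements of $G$, so $|D\Pi(S)|\lesssim|DS|$.

Parallel transport along the segments issuing from a point $z$ defines the smooth \emph{radial gauge} $\sigma$, which satisfies $|D\sigma(x)|\lesssim|x-z|\int_0^1f(z+t(x-z))\,\d t$. Averaging over $z$, we find for each ball $B$ of radius $R$ a radial gauge with
\begin{equation}\label{radial}
\fint_B|D\sigma|\lesssim R\fint_Bf,\qquad\sup_B|D\sigma|\lesssim R\sup_Bf.
\end{equation}
Similarly, by \cite[Section~4]{IL}, a smooth closed form $\alpha$ of positive degree has on each ball $\Omega$ a smooth primitive $\beta$ with
\begin{equation}\label{prim}
|\beta|\lesssim I_1(|\alpha|\chi_\Omega).
\end{equation}

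Suppose for the moment that $G$ is simply connected. Let $P_i$ be homogeneous generators of the algebra of invariant polynomials on $\mathfrak g$; their degrees $k_i$ are at least $2$. The \emph{Chern--Simons form} $\cs_i$ \cite{CS} is a smooth $(2k_i-1)$-form on $\rn\times G$ with $\d\,\cs_i=P_i(F_A)$. Its pullback $\cs_i(g)$ by the graph of a gauge is a polynomial in $A^g$ and its curvature, and
\begin{equation}\label{csbound}
|\cs_i(g)|\lesssim(|Dg|+f^{1/2})^{2k_i-1}.
\end{equation}
The restrictions $\omega_i$ of the forms $\cs_i$ to a fiber freely generate $H^*(G;\R)$ as an exterior algebra \cite{GHV}. Let $J_j=\{i:2k_i-1=j\}$. By the theorem of Cartan and Serre (see \cite{FHT}), the homomorphism
\[
\iota\colon\pi_j(G)\to\R^{J_j},\qquad\iota[\zeta]=\Big(\int\zeta^*\omega_i\Big)_{i\in J_j},
\]
has finite kernel, and its image is a lattice of full rank. In particular, $\pi_j(G)$ is finite if $J_j=\emptyset$. Write $\cs=(\cs_i)_{i\in J_j}$. If $\tau$ is a $j$-simplex, then $\cs$ is closed on $\tau\times G$, because $P_i(F_A)$ has degree $j+1$. Hence, for Lipschitz maps $g\colon\tau\to G$ and $\zeta\colon(\tau,\partial\tau)\to(G,1)$,
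\begin{equation}\label{twist}
\int_\tau\cs(g\zeta)-\int_\tau\cs(g)=\iota[\zeta].
\end{equation}

Finally, we describe our triangulations. Fix $\theta=(1000n)^{-1}$, a system of dyadic cubes, and a positive $1$-Lipschitz function $r$ on $\rn$. The maximal dyadic cubes $Q$ with $\diam Q\le\theta\min_Qr$ tile $\rn$. They satisfy $\diam Q\approx r$ on $Q$, and the sides of touching cubes differ by a factor of at most $2$. Coning the faces from their centers, in order of increasing dimension, gives a triangulation $\mathcal K(r)$ with finitely many shapes of simplices. The vertices lying in $Q$ belong to the grid of mesh $\ell(Q)/4$, where $\ell$ denotes the side length. For each simplex $\tau$ fix $x_\tau\in\tau$ and put
\[
r_\tau=r(x_\tau),\qquad B_\tau=B(x_\tau,2\theta r_\tau),\qquad B^*_\tau=B(x_\tau,r_\tau/2),\qquad f_\tau=f\chi_{B_\tau^*}.
\]
The balls $B_\tau^*$ have bounded overlap. If each vertex $v$ is moved within $B(v,cr(v))$, with $c=c(n)$ small, the resulting piecewise affine map has derivative within $\frac12$ of the identity. It produces a new triangulation with $\tau\subset B_\tau$, which we call a \emph{perturbation}. Integrals and derivatives on a simplex are taken along that simplex, and a simplex counts as one of its own faces.

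\begin{lemma}\label{lem:generic}
Let $K$ be a finite subcomplex of $\mathcal K(r)$, and let $u_\tau\ge0$, $\tau\in K$, be Borel functions. There is a perturbation such that $\fint_{\tau'}u_\tau\lesssim\fint_{B_\tau}u_\tau$ for each face $\tau'$ of each $\tau\in K$.

Moreover, there is $\delta_*=\delta_*(n)>0$ with the following property. If $d<n$ and each set $O\cap B_\tau$, $\tau\in K$, is covered by balls of radii $t_a\le r_\tau$ with $\sum_a(t_a/r_\tau)^{n-d}\le\delta_*$, then we may also require that the $d$-simplices of $K$ miss the set $O$.
\end{lemma}

\begin{proof}
Choose the vertices independently and uniformly in their balls. A point of $\tau'$ with fixed barycentric coordinates has one coordinate at least $\frac1{n+1}$, so its law has density $\lesssim r_\tau^{-n}$. Hence $\mathbb E\fint_{\tau'}u_\tau\lesssim\fint_{B_\tau}u_\tau$. Using a net of barycentric coordinates, we also see that a $d$-simplex $\tau$ meets a given ball of radius $t\le r_\tau$ with probability $\lesssim(t/r_\tau)^{n-d}$.

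Consider the random variables $\fint_{\tau'}u_\tau$, and the indicators of the events that a $d$-simplex meets one of its covering balls. Each depends on at most $n+1$ vertices, and each vertex affects at most $N=N(n)$ of them. Fix the vertices one at a time. By Markov's inequality, this can be done so that at each step no conditional expectation grows by a factor larger than $2N$. In the end each variable is at most $(2N)^{n+1}$ times its expectation. If $\delta_*$ is small, the indicators vanish.
\end{proof}

Boundedly many functions $u_\tau$ can be treated at once by normalizing and adding them. Call a $W^{1,q}$ gauge $\sigma$ \emph{regular} on a cell if it is of class $W^{1,q}$ on each face and its traces agree with its restrictions. Take smooth $\sigma_k$ with $\sum_k\|\sigma_k-\sigma\|_{W^{1,q}}^q<\infty$, and include $\sum_k(|\sigma_k-\sigma|^q+|\d\sigma_k-\d\sigma|^q)$ among the functions $u_\tau$. This shows that in Lemma~\ref{lem:generic} we may require a given gauge in $W^{1,q}(B_\tau)$ to be regular on $\tau$, for each $\tau$. For the same reason, a $W^{1,q}$ gauge is regular on almost every translate of a cube inside its domain.

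\section{Poincar\'e-Sobolev inequalities in rearrangement-invariant spaces}\label{sec:ri}

We begin with the main result.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be rearrangement-invariant spaces over $\rn$. Assume that either
\[
\text{\rm(a)}\quad p_X>\frac n2,\qquad\text{or}\qquad
\text{\rm(b)}\quad p_X>1\ \text{ and }\ \frac3{q_X}-\frac2{p_X}>\frac2n.
\]
If \eqref{hardy} holds, then there is a constant $C=C(n,G,X,Y)$ such that every connection $A$ with $|F_A|\in X$ admits $g\in W^{1,1}_\loc(\rn;G)$ with
\begin{equation}\label{main}
\|A^g\|_Y\le C\|F_A\|_X.
\end{equation}
In case {\rm(a)}, $g$ is locally Lipschitz.

Conversely, if $\dim G>0$, $q_X<n$, and every such connection admits a gauge satisfying \eqref{main}, then \eqref{hardy} holds.
\end{theorem}

\begin{remark}\label{rem:opt}
Condition (b) holds whenever $1<p_X=q_X<\frac n2$. If $t^{\frac1n-1}\chi_{(1,\infty)}\in X'$, the space $X^1$ of \cite[Theorem~3.1]{Mi} is the associate space of the norm $\|t^{1/n}\phi^{**}\|_{X'}$. By duality, \eqref{hardy} holds exactly when $X^1\subset Y$. So, under (a) or (b), we may take $Y=X^1$, and this choice is optimal if $\dim G>0$ and $q_X<n$.
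\end{remark}

We shall derive the theorem from two potential estimates.

\begin{theorem}\label{thm:sub}
Let $\frac n2<s<n$, and assume that $W_s$ is finite. Then there is a locally Lipschitz gauge $g$ on $\rn$ with $|A^g|\lesssim W_s$ almost everywhere.
\end{theorem}

\begin{theorem}\label{thm:super}
Let $1<s<\frac n2$, and let $q$ be a non-integer with
\[
s<q<q_0:=\frac{3ns}{2n-s}.
\]
Assume that $\min\{W_s,1\}\in L^q$ and that $W_s$ is finite. Then there is $g\in W^{1,q}_\loc(\rn;G)$ such that
\begin{equation}\label{super}
\int_{\{W_s\le\lambda\}}|A^g|^q\lesssim\int_{\rn}\min\{W_s,\lambda\}^q\quad\text{for every }\lambda>0.
\end{equation}
\end{theorem}

Note that $\frac{ns}{n-s}<q_0<2s<n$ when $s<\frac n2$. The first of these inequalities is what will allow us to reach the Sobolev exponent.

We make two reductions. First, it suffices to construct $g$ on an arbitrary ball $B$, with constants independent of $B$; the potential $W_s$ is still the global one. Indeed, $W_s$ is locally bounded, so the gauges on $B(0,k)$ are bounded in $W^{1,\infty}_\loc$, or in $W^{1,q}_\loc$. A subsequence converges weakly and almost everywhere, and both estimates pass to the limit.

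Second, we may assume that $G$ is simply connected. Indeed, split $A=A_0+A'$ according to the decomposition of $\mathfrak g$ into its center and $[\mathfrak g,\mathfrak g]$. Then $F_A=\d A_0+F_{A'}$ is the corresponding splitting of the curvature. By \eqref{prim}, there is a center-valued $\varphi$ with $|A_0+\d\varphi|\lesssim W_s$ on $B$. The form $A'$ is a connection for a compact simply connected group. If $g'$ is a gauge for $A'$, projected to $G$, then $g=e^\varphi g'$ gives $A^g=A_0+\d\varphi+(A')^{g'}$. \emph{Until the proof of Theorem~\ref{thm:main}, $G$ is simply connected.}

Our first lemma is a version of the small curvature theory of \cite{Uh,MR,TT}. What matters for us is that smallness is required only at the points where the estimate is claimed.

\begin{lemma}\label{lem:small}
Let $\Lambda=16\sqrt n$. There is $\eps_0=\eps_0(n,G)\in(0,1)$ with the following property. For a ball $B$ of radius $R$, put
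\[
\Sigma=\{x\in B:t^2m_1(x,t)\le\eps_0\text{ for all }t\le\Lambda R\}.
\]
Then there is a smooth gauge $g$ on an open set containing $\Sigma$ such that
\[
|Dg(x)|\lesssim\int_0^{\Lambda R}m_1(x,t)\,\d t\quad\text{for every }x\in\Sigma.
\]
\end{lemma}

\begin{proof}
By scaling, let $B=B(0,1)$. Put $h_k=2^{-k}$. For $v\in h_k\Z^n$, let $\sigma_{k,v}$ be a radial gauge satisfying \eqref{radial} on $B(v,6\sqrt n\,h_k)$. The \emph{parents} of $w\in h_{k+1}\Z^n$ are the points of $h_k\Z^n$ nearest to $w$, and $\av_w$ denotes the arithmetic mean over the parents $v$ of $w$. Set $g_{0,v}=\sigma_{0,0}$ for all $v$. Inductively, set $g_{k+1,w}=\sigma_{k+1,w}c_{k+1,w}$, where $c_{k+1,w}$ is a point of $G$ nearest to the matrix
\[
\av_w\fint_{B(w,h_{k+1})}\sigma_{k+1,w}^{-1}\,g_{k,v}.
\]

Fix $x\in\Sigma$. Let $E_k=B(x,2\sqrt n\,h_k)$ and $V_k=\{v\in h_k\Z^n:|v-x|_\infty\le2h_k\}$. The parents of points of $V_{k+1}$ lie in $V_k$. Put
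\[
\mu_k=h_k^2\,m_1(x,8\sqrt n\,h_k)\le\eps_0,\qquad
\nu_k=\max_{v,v'\in V_k\text{ adjacent}}\ \fint_{E_k}|g_{k,v}-g_{k,v'}|.
\]
Then $\nu_0=0$. We claim that
\begin{equation}\label{rec}
\nu_{k+1}\le\tfrac12\nu_k+C_0(\mu_k+\nu_k^2).
\end{equation}

Let $\sigma$ be one of the gauges $g_{k,v}$, $v\in V_k$. By \eqref{prod}, \eqref{radial} and the Poincar\'e inequality on $E_k$, there are constants $a_v,b_w\in G$ with
\[
\fint_{E_k}|g_{k,v}-\sigma a_v|+\fint_{E_k}|\sigma_{k+1,w}-\sigma b_w|\lesssim\mu_k,\qquad v\in V_k,\ w\in V_{k+1}.
\]
In particular, $|a_v-a_{v'}|\le\nu_k+C\mu_k$ for adjacent $v,v'$. Put $\bar a_w=\av_wa_v$. Since $G$ is a smooth compact submanifold, $\dist(\bar a_w,G)\lesssim(\nu_k+\mu_k)^2$. The matrix defining $c_{k+1,w}$ equals $b_w^{-1}\bar a_w+O(\mu_k)$. Therefore $c_{k+1,w}=b_w^{-1}\bar a_w+O(\mu_k+\nu_k^2)$, and
\[
\fint_{E_{k+1}}|g_{k+1,w}-\sigma\bar a_w|\lesssim\mu_k+\nu_k^2.
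\]
For adjacent $w,w'$, the difference $\bar a_w-\bar a_{w'}$ is one half of a mean of differences $a_v-a_{v'}$ with $v,v'$ adjacent. This proves \eqref{rec}.

If $\eps_0$ is small, \eqref{rec} gives by induction $\nu_k\lesssim\eps_0$ and $\nu_{k+1}\le\frac35\nu_k+C_0\mu_k$. As $\frac35\sqrt2<1$, Young's convolution inequality yields $\sum2^k\nu_k^2\lesssim\sum2^k\mu_k^2$. Multiplying \eqref{rec} by $2^{k+1}$ and summing, we obtain
\[
2^k\nu_k\lesssim\sum_j2^j\mu_j\lesssim\int_0^\Lambda m_1(x,t)\,\d t.
\]

Now take $k$ large. Let $\phi_v$, $v\in h_k\Z^n$, be a smooth partition of unity with $\phi_v$ supported in $\{|y-v|_\infty<h_k\}$ and $|\d\phi_v|\lesssim2^k$. Put $S=\sum_v\phi_vg_{k,v}$ and $\kappa=\sup_{2B}f$. By \eqref{prod} and the second bound in \eqref{radial}, the values $g_{k,v}(x)$, $v\in V_k$, differ by $O(\nu_k+h_k^2\kappa)$. Hence $g=\Pi(S)$ is defined near $x$, and $|Dg(x)|\lesssim2^k\nu_k+h_k\kappa$. If $\kappa>0$, then $\int_0^\Lambda m_1(\cdot,t)\,\d t$ has a positive lower bound on $B$, so the last term is absorbed for large $k$.
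\end{proof}

We shall combine this lemma with Hedberg's argument \cite{He}. Suppose that $t^2m_1(x,t)\le1$ for all $t\le\rho$, and put $\mathcal M=\sup_{t\le\rho}m_1(x,t)$. Then $\int_0^\rho m_1(x,t)\,\d t\le\min\{\rho\mathcal M,2\mathcal M^{1/2}\}$, and so
\begin{equation}\label{hedberg}
\Big(\int_0^\rho m_1(x,t)\,\d t\Big)^q\lesssim\rho^{2s-q}\mathcal M^s\quad\text{for }s\le q\le2s.
\end{equation}

The next lemma contains all the topology. It says that local gauges can be glued with uniform bounds, provided that the characteristic forms have primitives of the right size.

\begin{lemma}\label{lem:glue}
Let $K$ be a finite $d$-dimensional subcomplex of $\mathcal K(r)$, or of a perturbation of it, contained in a ball $\Omega$. Let $q>d\ge1$. For $2k_i\le d$, let $\beta_i$ be a smooth primitive of $P_i(F_A)$ on $\Omega$. Assume that near each $\tau\in K$ there is a smooth gauge $\sigma_\tau$ such that
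\begin{equation}\label{gluehyp}
\fint_{\tau'}\Big((r_\tau|D\sigma_\tau|)^q+(r_\tau^2f)^{q/2}+\sum_{2k_i\le d}r_\tau^{2k_i-1}|\beta_i|\Big)\le C_1
\end{equation}
for each face $\tau'$ of $\tau$. Then there is a Lipschitz gauge $g$ on $K$ such that
\begin{equation}\label{glue}
\fint_\tau|Dg|^q\le C(n,G,q,C_1)\,r_\tau^{-q}\quad\text{for each }\tau\in K\text{ with }\dim\tau\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $C_1$. Let $1\le j\le d$. Assume that $g$ is a Lipschitz gauge on $K$, homotopic to the constant map $1$, which satisfies \eqref{glue} on the skeleton $K^{j-1}$. For $j=1$ we take $g=1$. All continuous extensions below can be made Lipschitz by smoothing.

\emph{Step 1: controlled fillings.} Identify a $j$-simplex $\tau$ affinely with the standard one. The map $h=\sigma_\tau^{-1}g|_{\partial\tau}$ is nullhomotopic. By \eqref{prod}, it obeys a fixed bound in $W^{1,q}(\partial\tau)$. The family of all nullhomotopic Lipschitz maps obeying this bound is precompact in the uniform norm. Choose a fine finite net $\{h_a\}$ in this family, and a Lipschitz extension of each $h_a$ to $\tau$. Join $h$ to a nearby $h_a$ in a collar of $\partial\tau$ by $\Pi((1-t)h+th_a)$, and fill in with the extension of $h_a$. Multiplying by $\sigma_\tau$, we get a Lipschitz gauge $g_\tau$ on $\tau$ which equals $g$ on $\partial\tau$ and satisfies \eqref{glue}.

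If $j=d$, the gauges $g_\tau$ prove the lemma. Assume now that $j<d$.

\emph{Step 2: rounding.} This step is void if $J_j=\emptyset$. Put $\beta=(\beta_i)_{i\in J_j}$, and consider the cochain $\gamma(\tau)=\int_\tau(\cs(g)-\beta)$. It vanishes on $j$-cycles. Indeed, the form $\cs(1)-\beta$ is closed on $\Omega$, and the integral of $\cs(g)$ over a $j$-cycle does not change under homotopies of $g$. Hence $\gamma=\delta b$ for some $b\in C^{j-1}(K;\R^{J_j})$. The image of $\iota$ is a full lattice, so there is $z\in C^{j-1}(K;\pi_j(G))$ with $|b+\iota z|\lesssim1$.

Define a homotopy of the constant map on $K^{j-1}$ as follows. It is stationary on $K^{j-2}$. On each $(j-1)$-simplex $e$ it is a map $e\times[0,1]\to G$ which equals $1$ on the boundary and represents $z(e)$. Extend the homotopy to $K$, and let $\zeta$ be its final map. Then $\zeta=1$ on $K^{j-1}$. With the appropriate sign convention, the class of $\zeta$ on $\tau$ is $\delta z(\tau)$.

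Replace $g$ by $g\zeta$. This changes neither $g|_{K^{j-1}}$ nor the homotopy class of $g$. By \eqref{twist}, it turns $\gamma$ into $\delta(b+\iota z)$, which is bounded. In view of \eqref{gluehyp}, we now have $|\int_\tau\cs(g)|\lesssim1$ for every $j$-simplex $\tau$.

\emph{Step 3: correcting the fillings.} The map $g_\tau^{-1}g$ defines a class $z_\tau\in\pi_j(G)$. By \eqref{twist}, \eqref{csbound} and H\"older's inequality,
\[
|\iota z_\tau|\le\Big|\int_\tau\cs(g)\Big|+\Big|\int_\tau\cs(g_\tau)\Big|\lesssim1.
\]
So $z_\tau$ lies in a fixed finite subset of $\pi_j(G)$. Choose once and for all Lipschitz representatives of its elements on the standard simplex, and let $\zeta_\tau$ be the one representing $z_\tau$. Then $g_\tau\zeta_\tau$ satisfies \eqref{glue} and is homotopic to $g|_\tau$ relative to $\partial\tau$. Extending these homotopies to $K$ completes the inductive step.
\end{proof}

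\begin{proof}[Proof of Theorem~\ref{thm:sub}]
We may assume that $f\not\equiv0$. Set
\[
\Theta(x,t)=t\int_t^\infty m_s(x,u)\,\d u=\int_1^\infty(tv)^2m_s(x,tv)\,\frac{\d v}{v^2}.
\]
Since $s>\frac n2$, the quantity $t^2m_s(x,t)$ increases with the ball $B(x,t)$ and tends to infinity with $t$. Therefore
\[
t^2m_s(y,t)\le\Theta(y,t)\le\Theta(x,t+|x-y|).
\]
It follows that $r(x)=\sup\{t:\Theta(x,t)\le\eps_0\}$ is positive, finite and $1$-Lipschitz. From $\Theta(x,r(x))=\eps_0$ we get $1/r\lesssim W_s$.

For each $x$, Lemma~\ref{lem:small} applies to $B(x,2\theta r(x))$, with $\Sigma$ equal to the whole ball. By \eqref{hedberg}, it gives a gauge $\sigma_x$ on this ball with
\[
|D\sigma_x|\lesssim\min\big\{W_s,\ M(f\chi_{B(x,r(x)/2)})^{1/2}\big\}.
\]
By the maximal theorem, the mean of the $2s$-th power of the second function on the right is $\lesssim r(x)^{-2s}$.

For $u\ge r=r(x)$ we have $u\,m_s(x,u)\le\Theta(x,u)/u\le1/r$, and so $m_s(x,u)\le r^{-2}$. Hence, for $1\le k\le s$,
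\[
\fint_{B(x,r)}I_1(f^k)\lesssim\int_r^\infty m_s(x,u)^k\,\d u\le r^{-(2k-1)}.
\]

Let $K$ be a finite subcomplex of $\mathcal K(r)$ which covers a sufficiently large ball containing $B$. For $2k_i\le n$, take $\beta_i$ from \eqref{prim}; note that $k_i<s$. By the preceding estimates and Lemma~\ref{lem:generic}, a perturbation of $K$ satisfies \eqref{gluehyp} with $d=n$, $q=2s$ and $\sigma_\tau=\sigma_{x_\tau}$. Let $g$ be the gauge given by Lemma~\ref{lem:glue}.

It remains to turn the mean bound \eqref{glue} into a pointwise one. For $x\in B$ put $c_x=\sigma_x(x)^{-1}g(x)$. By \eqref{prod} and Morrey's inequality applied to $\sigma_x^{-1}g$,
\[
|g-\sigma_xc_x|\lesssim\delta^{1-\frac n{2s}}\quad\text{on }B(x,\delta r(x)),\qquad0<\delta<\theta.
\]
Fix $\delta=\delta(n,G,s)$ small. Take a partition of unity $\phi_a$ on $B$, subordinate to boundedly overlapping balls $B(x_a,\delta r(x_a))$, with $|\d\phi_a|\lesssim1/r$. Then $\tilde g=\Pi(\sum_a\phi_a\sigma_{x_a}c_{x_a})$ is defined on $B$, and $|D\tilde g|\lesssim W_s+1/r\lesssim W_s$.
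\end{proof}

We turn to the supercritical case. Let $s,q,q_0$ be as in Theorem~\ref{thm:super}, and put $d=\lfloor q\rfloor$, so that
\[
1\le d<q<\min\{d+1,2s\}.
\]
Since $d<2s$, the problem is subcritical on a generic $d$-dimensional skeleton. Since $q<d+1$, cells of higher dimension can be filled regardless of topology, as the next lemma shows.

\begin{lemma}\label{lem:ext}
Let $K$ be a finite complex, consisting either of the cubes of a grid or of simplices of a perturbation of $\mathcal K(r)$. Let $g$ be a Lipschitz gauge on a subcomplex $K_0\supset K^d$. For each cell $\tau\notin K_0$, let $\sigma_\tau$ be a $W^{1,q}$ gauge that is regular on $\tau$. Then $g$ has a $W^{1,q}$ extension to $K$ such that, for each $\tau\notin K_0$,
\[
\fint_\tau|Dg|^q\lesssim\sum_{\substack{\tau'\subset\tau,\ \tau'\in K_0\\ \dim\tau'\ge d}}\fint_{\tau'}|Dg|^q+\sum_{\substack{\tau''\subset\tau'\subset\tau\\ \tau'\notin K_0}}\fint_{\tau''}|D\sigma_{\tau'}|^q.
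\]
\end{lemma}

\begin{proof}
Proceed by induction on the dimension $j\ge d+1$ of $\tau$. Put $h=\sigma_\tau^{-1}g\in W^{1,q}(\partial\tau;G)$, and let $\pi$ be the radial projection onto $\partial\tau$ from the barycenter. Set $g=\sigma_\tau\,(h\circ\pi)$ on $\tau$. Since $q<j$, the map $h\circ\pi$ belongs to $W^{1,q}(\tau)$, has trace $h$, and satisfies $\fint_\tau|\d(h\circ\pi)|^q\lesssim\fint_{\partial\tau}|\d h|^q$. Now use \eqref{prod}.
\end{proof}

We now prove a local inequality. It is nonlinear, but its exponent $q$ may exceed the Sobolev conjugate of $s$. For a cube $Q$, let $Q^*$ be the concentric ball of radius $40n\,\ell(Q)$, and put
\[
e(Q)=\ell(Q)^2\Big(\fint_{Q^*}f^s\Big)^{1/s},\qquad
\mathcal E(Q)=\min_{g\in W^{1,q}(Q;G)}\int_Q|Dg|^q.
\]
The minimum is attained, by weak compactness.

\begin{proposition}\label{prop:local}
For every cube $Q$,
\[
\mathcal E(Q)\lesssim\Phi(Q):=\ell(Q)^{n-q}\big(e(Q)^s+e(Q)^{2q_0/3}\big).
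\]
\end{proposition}

\begin{proof}
By scaling, let $Q=[-\frac12,\frac12]^n$. Write $e=e(Q)$ and $f_*=f\chi_{Q^*}$. Let $L\ge8$ be an integer, to be chosen later; constants $C_L$ may depend on it. Divide $[-1,1]^n$ into cubes $Q_a$ of side $1/L$, and translate this grid by a vector $\omega$ chosen uniformly in $[0,1/L]^n$. The translated cubes cover $Q$ and lie in $\Omega=B(0,2\sqrt n)$. Let $Z$ be their $d$-skeleton.

\emph{Claim.} With probability at least $\frac34$, there is a Lipschitz gauge on $Z$ with $\int_Z|Dg|^q\le C_L\Phi(Q)$.

\emph{Step 1: the claim for small $e$.} Apply Lemma~\ref{lem:small} to $\Omega$. Each point of $\Omega\setminus\Sigma$ is the center of a ball in $Q^*$, of some radius $t$, with $t^{n-2s}\lesssim\int_{B(x,t)}f^s$. By Vitali's lemma, $\Omega\setminus\Sigma$ is covered by balls whose radii $t_a\lesssim1$ satisfy $\sum t_a^{n-2s}\lesssim e^s$. The skeleton meets a ball of radius $t_a$ with probability at most $C_Lt_a^{n-d}\le C_Lt_a^{n-2s}$. So $Z\subset\Sigma$ with probability at least $\frac78$, provided that $e\le e_L$ for a suitable $e_L>0$. In that event $|Dg|^q\lesssim(Mf_*)^s$ on $Z$, by \eqref{hedberg}. Since $\mathbb E\int_Z(Mf_*)^s\le C_Le^s$, the claim follows from Markov's inequality.

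\emph{Step 2: the claim for $e>e_L$.} Consider the bounded function
\[
U=(Mf_*)^{1/2}+\sum_{2\le k\le d/2}\big(I_1f_*^k\big)^{\frac1{2k-1}}.
\]
Each $k$ in the sum is less than $s$. By the Hardy--Littlewood--Sobolev inequality, the $k$-th term has norm $\lesssim e^{k/(2k-1)}$ in the Lebesgue space whose reciprocal exponent is
\[
\frac{k/s-1/n}{2k-1}=\frac1{2s}+\frac1{2k-1}\Big(\frac1{2s}-\frac1n\Big)\le\frac1{q_0}.
\]
The last inequality uses $k\ge2$, that is, the absence of an abelian factor. The first term of $U$ has $L^{2s}$ norm $\lesssim e^{1/2}$. Thus
\begin{equation}\label{U}
\int_{Q^*}U^{q_0}\lesssim1+e^{2q_0/3}.
\end{equation}

Subdivide the $d$-faces of the grid dyadically. Call one of the resulting closed $d$-cubes $T$, of side $t=2^{-i}/L$, \emph{bad} if $\fint_\tau(tU)^{q_0}>\eps$ for some simplex $\tau\subset T$ with vertices on the grid of mesh $t/4$. Single vertices count as simplices, and $\eps>0$ is a small constant independent of $L$. There are at most $C_Lt^{-d}$ cubes of side $t$. Each is bad with probability at most $C_Lt^{q_0}\int_{Q^*}U^{q_0}$. As $q<q_0$, summing over $t$ gives
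\begin{equation}\label{bad}
\mathbb E\sum_{T\text{ bad}}\ell(T)^{d-q}\le C_L\int_{Q^*}U^{q_0}.
\end{equation}

Since $U$ is bounded, only finitely many cubes are bad. Hence
\[
r(x)=\min\Big\{\frac1L,\ \min_{T\text{ bad}}\big(\ell(T)+\dist(x,T)\big)\Big\}
\]
is positive and $1$-Lipschitz. Because $q>d$,
\begin{equation}\label{tails}
\int_Zr^{-q}\le C_L\Big(1+\sum_{T\text{ bad}}\ell(T)^{d-q}\Big).
\end{equation}

Build $\mathcal K(r)$ from the dyadic subdivisions of the translated grid, so that $Z$ is a subcomplex. We verify \eqref{gluehyp} on $Z$. A cube $T$ containing a point $y$ and satisfying $\ell(T)<r(y)$ is not bad. This has two consequences. First, $\fint_\tau(r_\tau U)^{q_0}\lesssim1$ for all simplices $\tau\subset Z$. Second, let $y\in Z$ and $t\le r(y)/2$, and let $v$ be a vertex of a cube $T\ni y$ with $t/2<\ell(T)\le t$. Then
\[
t^2m_1(y,t)\lesssim t^2Mf_*(v)\lesssim\eps^{2/q_0}.
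\]
So, for small $\eps$, Lemma~\ref{lem:small} on $B_\tau$ has $\tau\subset\Sigma$. By \eqref{hedberg}, it gives $\sigma_\tau$ with $|D\sigma_\tau|\lesssim U$ on $\tau$. Moreover $f^{1/2}\le U$ on $\Omega$, and \eqref{prim} gives primitives with $|\beta_i|\lesssim U^{2k_i-1}$. Thus \eqref{gluehyp} holds.

Lemma~\ref{lem:glue} now gives a gauge with $\int_Z|Dg|^q\lesssim\int_Zr^{-q}$. The claim follows from \eqref{U}--\eqref{tails}, Markov's inequality and $e>e_L$.

\emph{Step 3: iteration.} Let $Q_a'$ be the cube of side $4/L$ concentric with $Q_a$. It contains $Q_a+\omega$ in its interior. Let $\sigma_a$ be a minimizer for $\mathcal E(Q_a')$. Almost surely $\sigma_a$ is regular on $Q_a+\omega$. For each face $\tau$ of $Q_a$,
\[
\mathbb E\ L^{-n}\fint_{\tau+\omega}|D\sigma_a|^q\le\mathcal E(Q_a').
\]
Choose $\omega$ for which the claim holds and the sum of the quantities $L^{-n}\fint_{\tau+\omega}|D\sigma_a|^q$ is at most twice its expectation. Apply Lemma~\ref{lem:ext} with $K_0=Z$, using on each cell the gauge $\sigma_a$ of a cube containing it. We obtain
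\begin{equation}\label{iter}
\mathcal E(Q)\le C_L\Phi(Q)+C_2\sum_a\mathcal E(Q_a'),
\end{equation}
where $C_2$ does not depend on $L$.

The balls $(Q_a')^*$ lie in $Q^*$, and their overlap is bounded independently of $L$. Furthermore,
\[
\frac{2q_0}3>s,\qquad n+\Big(2-\frac ns\Big)\frac{2q_0}3=q_0<2s.
\]
Hence $\sum_a\Phi(Q_a')\lesssim L^{q-q_0}\Phi(Q)$. Choose $L$ so large that $C_2\sum_a\Phi(Q_a')\le\frac12\Phi(Q)$ and $C_2(2L)^n(4/L)^{n+q}\le\frac12$.

Iterate \eqref{iter} $N$ times. The terms containing $\Phi$ add up to at most $2C_L\Phi(Q)$. The remainder involves $(2L)^{nN}$ cubes in $Q^*$ of side $\ell=(4/L)^N$. For each of them the radial gauge gives $\mathcal E\lesssim\ell^{n+q}\sup_{Q^*}f^q$. So the remainder tends to zero as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Write $W=W_s$. Fix a small $\eps_1\in(0,\eps_0)$, and put
\[
R(x)=\sup\{t:t^2m_s(x,t)\ge\eps_1\},\qquad O=\{x:t^2m_1(x,t)>\eps_0\text{ for some }t\},
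\]
where $\sup\emptyset=0$. If $t^2m_s(y,t)\ge\eps_1$, then $W\gtrsim1/t$ on any fixed dilate of $B(y,t)$. Since $\min\{W,1\}\in L^q$ and $q<n$, it follows that $R$ is bounded. Define
\[
r(x)=\max\Big\{r_0,\ \sup_y\big(2R(y)-|x-y|\big)\Big\},\qquad0<r_0\le1.
\]
This function is bounded and $1$-Lipschitz, and $r>R$. Thus $r(x)^2m_s(x,r(x))<\eps_1$ for every $x$.

Let $K$ consist of the simplices of $\mathcal K(r)$ that meet a sufficiently large ball containing $B$, together with their faces. Since $f$ is locally bounded, we can choose $r_0$ so small that $R>r_0$ on $O\cap B_\tau$ for all $\tau\in K$.

\emph{Step 1: choice of the skeleton.} Let $y\in O\cap B_\tau$ and $t^2m_1(y,t)>\eps_0$. Then $t<r(y)$ and
\[
\eps_0<t^2m_s(y,t)\le(r(y)/t)^{\frac ns-2}\eps_1.
\]
So $t\le r_\tau/5$ if $\eps_1$ is small. By Vitali's lemma, $O\cap B_\tau$ is covered by balls of radii $t_a\le r_\tau$ with
\[
\sum_a(t_a/r_\tau)^{n-d}\le\sum_a(t_a/r_\tau)^{n-2s}\lesssim r_\tau^{2s-n}\int_{B_\tau^*}f^s\lesssim\eps_1^s.
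\]
The constants here do not depend on $\eps_1$. We fix $\eps_1$ so that the sum is at most $\delta_*$.

Put $\kappa_\tau=r_\tau^{2s-q}\int_{B_\tau^*}f^s$. The cube of side $4\theta r_\tau$ centered at $x_\tau$ has $e\lesssim1$, and its associated ball lies in $B_\tau^*$. So Proposition~\ref{prop:local} gives a gauge $\sigma_\tau$ with $\int_{B_\tau}|D\sigma_\tau|^q\lesssim\kappa_\tau$. By Lemma~\ref{lem:generic}, we can perturb $K$ so that its $d$-skeleton misses $O$, each $\sigma_\tau$ is regular on $\tau$, and
\begin{equation}\label{faces}
r_\tau^n\fint_{\tau'}\big(|D\sigma_\tau|^q+r_\tau^{2s-q}(Mf_\tau)^s\big)\lesssim\kappa_\tau\quad\text{for each face $\tau'$ of $\tau$}.
\end{equation}

\emph{Step 2: construction of the gauge.} Let $K_0\supset K^d$ be the subcomplex of the simplices that miss $O$. Lemma~\ref{lem:small}, applied to a ball containing $K$, gives a gauge $g$ with $|Dg|\lesssim W_1\le W$ on $K_0$. Extend it to $K$ by Lemma~\ref{lem:ext}.

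Let $\tau\notin K_0$ be an $n$-simplex, let $\tau'\in K_0$ be a face of $\tau$, and let $y\in\tau'$. Split the integral defining $W_1(y)$ at $t=r_{\tau'}/4$, and use \eqref{hedberg} for the small radii. This gives
\[
|Dg(y)|^q\lesssim\inf_\tau W^q+r_{\tau'}^{2s-q}Mf_{\tau'}(y)^s.
\]
Together with \eqref{faces} and Lemma~\ref{lem:ext}, this shows that
\begin{equation}\label{cell}
\int_\tau|Dg|^q\lesssim|\tau|\inf_\tau W^q+\sum_{\tau'\subset\tau}\kappa_{\tau'}.
\end{equation}

\emph{Step 3: summation.} From the balls $B(y,R(y))$ with $R(y)>0$, select by Vitali's lemma disjoint balls $B_a$, of radii $R_a$, such that each $B(y,R(y))$ lies in some $5B_a$.

An $n$-simplex $\tau\notin K_0$ contains a point $x\in O$. By the choice of $r_0$, there is $y$ with $2R(y)-|x-y|\ge r(x)/2$. Hence we can assign to $\tau$ an index $a$ such that $r_\tau\lesssim R_a$ and $B^*_{\tau'}\subset C_3B_a$ for all faces $\tau'$ of $\tau$. Here $C_3>1$ is a constant. Using $q<2s$, the bounded overlap of the balls $B_{\tau'}^*$, and the definition of $R$, we get
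\begin{equation}\label{sum}
\sum_{\tau\text{ assigned to }a}\ \sum_{\tau'\subset\tau}\kappa_{\tau'}\lesssim R_a^{2s-q}\int_{C_3B_a}f^s\lesssim R_a^{n-q}.
\end{equation}

Fix $\lambda>0$. Recall that $W\gtrsim1/R_a$ on $C_3B_a$. If a simplex assigned to $a$ meets $\{W\le\lambda\}$, then $1/R_a\lesssim\lambda$, and therefore
\[
R_a^{n-q}\lesssim\int_{B_a}\min\{W,\lambda\}^q.
\]
Likewise, $|\tau|\inf_\tau W^q\le\int_\tau\min\{W,\lambda\}^q$ if $\tau$ meets $\{W\le\lambda\}$. Sum \eqref{cell} over such simplices, and use \eqref{sum} and the disjointness of the balls $B_a$. Since $|Dg|\lesssim W$ on $K_0$, we obtain \eqref{super} on $B$.
\end{proof}

We can now prove the main result. The group $G$ is again an arbitrary compact connected Lie group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $f\not\equiv0$. Let $1<s<p_X$, and put $\phi=\big((Mf^s)^{1/s}\big)^{**}$. Since $m_s(x,t)\lesssim\fint_{B(x,t)}(Mf^s)^{1/s}$, we have $W_s\lesssim I_1(Mf^s)^{1/s}$. By O'Neil's inequality and \eqref{boyd1},
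\[
W_s^*\lesssim H\phi,\qquad\|\phi\|_X\lesssim\|f\|_X.
\]
In particular, \eqref{hardy} gives $\|W_s\|_Y\lesssim\|f\|_X$, so $W_s$ is finite. In case (a), choose $s\in(\frac n2,\min\{p_X,n\})$ and apply Theorem~\ref{thm:sub}.

Condition (b) implies $q_X<\frac n2$, and it can be written as $\frac2{3p_X}-\frac1{3n}<\frac1{q_X}-\frac1n$. Since $\frac1{q_0}=\frac2{3s}-\frac1{3n}$, we can choose $s$ close to $p_X$ and a non-integer $q\in(s,q_0)$ such that $\alpha:=\frac1n+\frac1q<\frac1{q_X}$. The function
\[
\psi(t)=t^{-\alpha}\int_t^\infty\phi(u)u^{\alpha-1}\,\d u
\]
is nonincreasing, and $\|\psi\|_X\lesssim\|f\|_X$ by \eqref{boyd2}. Minkowski's integral inequality gives
\[
W_s^*(t)+\Big(\frac1t\int_t^\infty(W_s^*)^q\Big)^{1/q}\lesssim t^{1/n}\psi(t)\lesssim H\psi(t/2).
\]
In particular, $\min\{W_s,1\}\in L^q$, and Theorem~\ref{thm:super} applies. Take $\lambda=W_s^*(t)$ in \eqref{super}. As $|\{W_s>\lambda\}|\le t$, Chebyshev's inequality yields
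\[
(A^g)^*(2t)\lesssim W_s^*(t)+\Big(\frac1t\int_t^\infty(W_s^*)^q\Big)^{1/q}\lesssim H\psi(t/2).
\]
Dilations are bounded on $Y$, so \eqref{main} follows from \eqref{hardy}.

For the converse, let $0\le\phi\in C_c^\infty(0,\infty)$. Let $\eta\colon[0,\infty)\to[0,1]$ be smooth, equal to $0$ near zero and to $1$ near infinity. With $t=|B(0,|x|)|$ and $\delta>0$, put
\[
w(x)=\eta(|x|/\delta)H\phi(t),\qquad a=\frac w{|x|}(x_1\,\d x_2-x_2\,\d x_1).
\]
Then $|\d a|\lesssim\phi(t)+t^{-1/n}H\phi(t)$. As $q_X<n$, \eqref{boyd2} gives $\|\d a\|_X\lesssim\|\phi\|_X$, uniformly in $\delta$.

Let $A=\eps a\xi$, where $\xi\in\mathfrak g$ and $|\xi|=1$. Then $F_A=\eps\,\d a\,\xi$. Let $g$ satisfy \eqref{main}. On almost every orbit $c$ of the rotations of the $(x_1,x_2)$-plane, $g$ is absolutely continuous. Comparing $g$ with parallel transport around $c$, we get, for small $\eps$,
\[
\oint_c|Dg|\ge\Big|\exp\Big(-\eps\xi\oint_ca\Big)-1\Big|\ge\frac\eps2\Big|\oint_ca\Big|.
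\]
Thus the mean of $|Dg|$ over the orbit of $x$ is at least $\frac\eps2w(x)(x_1^2+x_2^2)^{1/2}/|x|$. Averaging over rotations does not increase the norm of $Y$. Summing over all pairs of coordinates, we obtain $\|w\|_Y\lesssim\|\phi\|_X$. Letting $\delta\to0$ and using the Fatou property gives \eqref{hardy} for $\phi$. General $\phi\ge0$ are reached by truncation and mollification in the variable $\log t$.
\end{proof}

\section{Poincar\'e-Sobolev inequalities in Lebesgue spaces}\label{sec:leb}

For Lebesgue spaces the conditions of Theorem~\ref{thm:main} exclude, within $(1,n)$, only one exponent. In general that exponent has to be excluded.

\begin{theorem}\label{thm:leb}
Let $1<p<n$.
\begin{enumerate}
\item If $p\ne\frac n2$, then every connection with $F_A\in L^p$ admits a gauge $g\in W^{1,p^*}_\loc(\rn;G)$ with
\[
\|A^g\|_{L^{p^*}}\lesssim\|A^g\|_{L^{p^*,p}}\le C(n,p,G)\|F_A\|_{L^p}.
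\]
\item If $\pi_{n-1}(G)\ne0$, then there is a connection with compactly supported curvature such that $A^g\notin L^n$ for every $g\in W^{1,1}_\loc(\rn;G)$.
\end{enumerate}
In particular, for $G=SU(2)$ and $n\ge4$, the inequality \eqref{gauge} holds for all connections if and only if $p\ne\frac n2$.
\end{theorem}

\begin{proof}
Part (1) is Theorem~\ref{thm:main} combined with Hardy's inequality $H\colon L^p\to L^{p^*,p}$.

Part (2) is the instanton obstruction recalled in \cite{PR}. Let $\gamma\colon\mathbb S^{n-1}\to G$ be smooth and not nullhomotopic, and extend it $0$-homogeneously. Let $A$ be a connection equal to $-\d\gamma\,\gamma^{-1}$ for $|x|\ge1$. Suppose that $A^g\in L^n$. Then $g\in W^{1,n}_\loc$, and $h=\gamma^{-1}g$ satisfies $|\d h|=|A^g|$ for $|x|>1$.

Consequently, $R\int_{\partial B(0,R)}|\d h|^n$ is as small as we like for a set of radii of positive measure. By Morrey's inequality, $h$ is nullhomotopic on these spheres. Smooth maps are dense in $W^{1,n}(B;G)$ for every ball $B$ \cite{SU}, so $g$ is nullhomotopic on almost every sphere. Hence $\gamma=gh^{-1}$ is nullhomotopic, a contradiction.

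The last assertion follows because $\pi_k(\mathbb S^3)\ne0$ for all $k\ge3$ \cite{IMW}.
\end{proof}

\begin{remark}
The same argument shows that, for this connection, no \emph{continuous} gauge has $A^g\in L^q$ when $n-1<q<n$. So singular gauges are unavoidable in Theorem~\ref{thm:super}.

We do not decide here the case $p=1$, nor the case $p=\frac n2$ with $\pi_{n-1}(G)=0$. We also do not know whether (b) can be relaxed to $1<p_X\le q_X<\frac n2$.
\end{remark}

\section{Examples}\label{sec:ex}

For $\A=[\alpha_0,\alpha_\infty]$, let $\ell^\A(t)$ equal $(1+|\log t|)^{\alpha_0}$ on $(0,1)$ and $(1+\log t)^{\alpha_\infty}$ on $[1,\infty)$. The Lorentz--Zygmund space $L^{p,q;\A}$ is given by the functional $\|t^{\frac1p-\frac1q}\ell^\A(t)\phi^*(t)\|_{L^q(0,\infty)}$. For $1<p<\infty$, both its Boyd indices equal $p$. The corresponding spaces $X^1$ are listed in \cite[Theorem~5.1]{Mi}, so Theorem~\ref{thm:main} and Remark~\ref{rem:opt} give the following result.

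\begin{theorem}
Let $p\in(1,n]$, $p\ne\frac n2$, and $q\in[1,\infty]$. Then every connection with $F_A\in L^{p,q;\A}$ admits a gauge with $\|A^g\|_Y\le C\|F_A\|_{L^{p,q;\A}}$, where
\[
Y=\begin{cases}
L^{p^*,q;\A}&\text{if }p<n,\\
L^{\infty,q;[\alpha_0-1,\alpha_\infty-1]}&\text{if }p=n,\ \alpha_0<1-\frac1q<\alpha_\infty,\\
L^\infty&\text{if }p=n,\ q=1,\ \A=[0,0].
\end{cases}
\]
If $p<n$ and $\dim G>0$, then $Y$ is the optimal rearrangement-invariant space.
\end{theorem}

The last case is the nonlinear counterpart of Rabier's theorem. Our final example concerns the Yang--Mills energy. It follows from Theorem~\ref{thm:leb} with $p=2$ and H\"older's inequality in Lorentz spaces, since $|x|^{-2}\in L^{n/2,\infty}$.

\begin{theorem}
Let $n\ge3$ and $n\ne4$. Then every connection of finite Yang--Mills energy admits a gauge $g$ such that
\[
\Big(\int_{\rn}|A^g|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}+\sup_{y\in\rn}\int_{\rn}\frac{|A^g(x)|^2}{|x-y|^2}\,\d x\le C(n,G)\int_{\rn}|F_A|^2.
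\]
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Ba} T.~Ba\l aban. Averaging operations for lattice gauge theories. \emph{Comm. Math. Phys.} 98 (1985), 17--51.

\bibitem{BS} C.~Bennett and R.~Sharpley. \emph{Interpolation of operators}. Academic Press, 1988.

\bibitem{Be} F.~Bethuel. The approximation problem for Sobolev maps between two manifolds. \emph{Acta Math.} 167 (1991), 153--206.

\bibitem{BCHZ} B.~Bringmann, S.~Cao, M.~Hairer, and W.~Zhao. Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation. arXiv:2611.03640.

\bibitem{CDMW} G.R.~Chambers, D.~Dotterrer, F.~Manin, and S.~Weinberger. Quantitative null-cobordism. \emph{J. Amer. Math. Soc.} 31 (2018), 1165--1203.

\bibitem{CS} S.S.~Chern and J.~Simons. Characteristic forms and geometric invariants. \emph{Ann. of Math.} 99 (1974), 48--69.

\bibitem{Ch} I.~Chevyrev. Yang--Mills measure on the two-dimensional torus as a random distribution. \emph{Comm. Math. Phys.} 372 (2019), 1027--1058.

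\bibitem{FHT} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas. \emph{Rational homotopy theory}. Springer, 2001.

\bibitem{GHV} W.~Greub, S.~Halperin, and R.~Vanstone. \emph{Connections, curvature, and cohomology, Vol.~III}. Academic Press, 1976.

\bibitem{He} L.I.~Hedberg. On certain convolution inequalities. \emph{Proc. Amer. Math. Soc.} 36 (1972), 505--510.

\bibitem{IMW} S.O.~Ivanov, R.~Mikhailov, and J.~Wu. On nontriviality of certain homotopy groups of spheres. \emph{Homology Homotopy Appl.} 18 (2016), 337--344.

\bibitem{IL} T.~Iwaniec and A.~Lutoborski. Integral estimates for null Lagrangians. \emph{Arch. Rational Mech. Anal.} 125 (1993), 25--79.

\bibitem{Ma} F.~Manin. Plato's cave and differential forms. \emph{Geom. Topol.} 23 (2019), 3141--3202.

\bibitem{MR} Y.~Meyer and T.~Rivi\`ere. A partial regularity result for a class of stationary Yang--Mills fields in high dimension. \emph{Rev. Mat. Iberoamericana} 19 (2003), 195--219.

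\bibitem{Mi} Z.~Mihula. Poincar\'e-Sobolev inequalities with rearrangement-invariant norms on the entire space. \emph{Math. Z.} 298 (2021), 1623--1640. Theorem numbers refer to the arXiv version of January 2020.

\bibitem{ON} R.~O'Neil. Convolution operators and $L(p,q)$ spaces. \emph{Duke Math. J.} 30 (1963), 129--142.

\bibitem{PR} M.~Petrache and T.~Rivi\`ere. Global gauges and global extensions in optimal spaces. \emph{Anal. PDE} 7 (2014), 1851--1899.

\bibitem{Ra} P.J.~Rabier. Uniformly local spaces and refinements of the classical Sobolev embedding theorems. \emph{Ark. Mat.} 56 (2018), 409--440.

\bibitem{SU} R.~Schoen and K.~Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. \emph{J. Differential Geom.} 18 (1983), 253--268.

\bibitem{TT} T.~Tao and G.~Tian. A singularity removal theorem for Yang--Mills fields in higher dimensions. \emph{J. Amer. Math. Soc.} 17 (2004), 557--593.

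\bibitem{Uh} K.~Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.} 83 (1982), 31--42.

\bibitem{Wa} Y.~Wang. Sharp estimate of global Coulomb gauge. arXiv:1808.01685.

\bibitem{Wh} B.~White. Homotopy classes in Sobolev spaces and the existence of energy minimizing maps. \emph{Acta Math.} 160 (1988), 1--17.

\end{thebibliography}

\end{document}
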